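\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}
\usepackage[shortlabels]{enumitem}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\Cbb}{\mathbb C}
\newcommand{\Lb}{\mathbb L}
\newcommand{\Ab}{\mathbb A}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Y}{\mathsf E}
\newcommand{\per}{\mathsf p}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dpr}[1]{\langle #1\rangle}
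\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}

\begin{document}
\title[Light structures under a buckling constraint]{Shape optimization of light structures under a buckling constraint: the limit theory in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The optimal light structures of Michell and Bouchitt\'e consist of infinitely slender members, and those in compression would buckle. This work determines the vanishing-mass limit of the planar minimum-compliance problem when the designs are required to be stable. For shapes of volume $\e$, loaded at the stress level $\delta_\e$, the outcome is decided by the limit $\gamma$ of $\delta_\e\log(1/\e)/\log\log(1/\e)$. We prove that the constrained energies $\Gamma$-converge to an explicit convex functional. In it, a mass equal to $8\gamma/\Y$ times the compressive force, where $\Y$ is Young's modulus, is spent on bracing and provides no stiffness. It follows that, for every smooth load, Michell's layouts remain precisely the optimal ones up to an explicit value of $\gamma$, beyond which no stable designs of bounded compliance exist. The lower bound makes no assumption on the geometry of the shapes. It is attained by Cantor-type sandwich walls.
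\end{abstract}

\maketitle

\section{Introduction}

Michell's theory~\cite{Michell} predicts the layout of the stiffest structure that can be built from a small amount of material. Bouchitt\'e~\cite{Bouchitte} conjectured how it arises from linearized elasticity as the volume tends to zero. The convergence of minimizers was proved for the Frobenius norm by Babadjian, Iurlano and Rindler~\cite{BIR}, and for every Hooke's law by Andreakis, Iurlano and Rindler~\cite{AIR}. See also~\cite{Olbermann} for a soft volume constraint, and~\cite{GR} for the related Vanishing Mass Conjecture.

None of these works takes stability into account. Yet a light structure in compression usually fails by buckling, and this is the classical objection to Michell's theory~\cite{Cox,Rozvany}. One would like to know how much material it takes to make a light structure stable, and whether the optimal layout changes as a result. We answer both questions exactly in the plane, for isotropic materials.

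We use the setting of~\cite{BIR,AIR}. Let $\Omega\subset\R^2$ be a bounded smooth domain. Let $f\in C^\infty(\partial\Omega;\R^2)$ be a nonzero load with vanishing resultant force and moment, regarded as a measure on $\R^2$. Let $\Cbb$ be an isotropic, positive definite Hooke's law and put $j^*(\tau):=\frac12\dpr{\Cbb^{-1}\tau,\tau}$. Young's modulus $\Y$ is defined by $j^*(q\otimes q)=1/(2\Y)$ for unit vectors $q$.

We denote by $X(\Omega)$ the set of pairs $(\sigma,\mu)$, where $\mu$ is a probability measure on $\overline\Omega$ and $\sigma\in L^2(\mu)$ is a field of symmetric matrices with
\[
 -\dive(\sigma\mu)=f\qquad\text{in }\R^2 .
\]
The pair belongs to $X_\e(\Omega)$ if $\mu=\e^{-1}\one_\omega\dd x$ for a Lipschitz domain $\omega\subset\Omega$ with $\partial\Omega\subset\partial\omega$ and $|\omega|=\e$. We write $(\sigma_\e,\mu_\e)\to(\sigma,\mu)$ if $\mu_\e\to\mu$ and $\sigma_\e\mu_\e\to\sigma\mu$ weakly* as measures.

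For $\delta>0$, the field $\delta\sigma$ is a stress in the body $\omega$ that balances the load $\delta\e f$. We call $(\sigma,\mu)\in X_\e(\Omega)$ \emph{$\delta$-stable} if
\begin{equation}\label{eq:stable}
 \int_\omega\dpr{\Cbb e(v),e(v)}+\delta\dpr{\nabla v\,\sigma,\nabla v}\dd x\ge0
 \qquad\text{for all }v\in C^\infty(\overline\Omega;\R^2)\text{ with }\int_\Omega\curl v\dd x=0 ,
\end{equation}
where $e(v)$ is the symmetric part of $\nabla v$. This is the standard linearized buckling criterion under dead loads; see~\cite{GT} for its relation to finite elasticity. The side condition only removes the rotation of the body as a whole. Given stress levels $\delta_\e>0$, we set
\[
 \mathscr E_\e(\sigma,\mu):=\begin{cases}\displaystyle\int j^*(\sigma)\dd\mu&\text{if }(\sigma,\mu)\in X_\e(\Omega)\text{ is $\delta_\e$-stable},\\ +\infty&\text{otherwise.}\end{cases}
\]

For a symmetric matrix $\tau$, let $|\tau|_1$ be the sum of the moduli of its eigenvalues, and let $|\tau|_-$ be the same sum over the negative eigenvalues. For $\gamma\ge0$ we define
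\[
 \overline{\mathscr E}_\gamma(\sigma,\mu):=\int\frac{|\sigma|_1^2}{2\,(\Y-8\gamma|\sigma|_-)}\dd\mu ,
\]
where the integrand is $+\infty$ if $8\gamma|\sigma|_-\ge\Y$. For $\gamma=0$ this is Bouchitt\'e's functional. Finally, let
\[
 \kappa(\e):=\frac{\log\log(1/\e)}{\log(1/\e)} .
\]
Our main result is the following.

\begin{thm}\label{thm:main}
Assume that $\delta_\e/\kappa(\e)\to\gamma\in[0,\infty)$ as $\e\downarrow0$, and let $(\sigma,\mu)\in X(\Omega)$.
\begin{enumerate}[(i)]
\item {\bf Lower bound.} If $(\sigma_\e,\mu_\e)\to(\sigma,\mu)$, then
\[
 \liminf_{\e\downarrow0}\mathscr E_\e(\sigma_\e,\mu_\e)\ge\overline{\mathscr E}_\gamma(\sigma,\mu).
\]
\item {\bf Upper bound.} If $\overline{\mathscr E}_\gamma(\sigma,\mu)<\infty$, then there are $(\sigma_\e,\mu_\e)\to(\sigma,\mu)$ with
\[
 \lim_{\e\downarrow0}\mathscr E_\e(\sigma_\e,\mu_\e)=\overline{\mathscr E}_\gamma(\sigma,\mu).
\]
\end{enumerate}
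\end{thm}

In physical terms, a member that carries a compressive force $P$ needs a cross-section $8P/(\Y\kappa(\e))$ in addition to its load-bearing one. This cost is linear in the force. By Maxwell's lemma~\cite{Maxwell}, the difference between total tension and total compression is fixed by the load, so the cost does not affect the choice of layout. To state this precisely, let
\begin{equation}\label{eq:michell}
 \mathfrak m:=\min\bigl\{|\lambda|_1(\overline\Omega):\ \supp\lambda\subset\overline\Omega,\ -\dive\lambda=f\bigr\},
 \qquad \mathfrak c:=\frac12\Bigl(\mathfrak m-\int_{\partial\Omega}f\cdot x\Bigr),
\end{equation}
where $\lambda$ ranges over symmetric matrix-valued measures. This is Michell's problem, and $\mathfrak c=|\lambda|_-(\overline\Omega)$ for each of its solutions.

\begin{cor}\label{cor:main}
Let $\delta_\e/\kappa(\e)\to\gamma\in[0,\infty)$. If $8\gamma\mathfrak c\ge\Y$, then $\inf\mathscr E_\e\to\infty$. If $8\gamma\mathfrak c<\Y$, then
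\[
 \lim_{\e\downarrow0}\ \inf\mathscr E_\e=\frac{\mathfrak m^2}{2\,(\Y-8\gamma\mathfrak c)} .
\]
In the latter case, the limit points of almost-minimizers $(\sigma_\e,\mu_\e)$ are exactly the pairs for which $\lambda=\sigma\mu$ solves Michell's problem~\eqref{eq:michell} and
\[
 \mu=\Bigl(1-\frac{8\gamma\mathfrak c}{\Y}\Bigr)\frac{|\lambda|_1}{\mathfrak m}+\frac{8\gamma}{\Y}\,|\lambda|_- .
\]
Moreover, $\int|\sigma_\e-\sigma_\e^{\rm el}|^2\dd\mu_\e\to0$, where $\sigma_\e^{\rm el}$ is the elastic stress of the shape $\mu_\e$.
\end{cor}

Stability at one level implies stability at all lower levels. Hence, if $\delta_\e/\kappa(\e)\to\infty$, Theorem~\ref{thm:main}~(i) shows that only tensile stresses survive in the limit.

Two limitations should be noted. First, like the functional of~\cite{BIR,AIR}, $\mathscr E_\e$ admits all equilibrated stresses, so a design may be prestressed. The lower bound covers in particular all designs without prestress. The designs in the upper bound use a prestress. For almost-minimizers it tends to zero by Corollary~\ref{cor:main}, but we do not prove that it can be omitted. Second, the result is two-dimensional. In space, bracing made of thin webs can itself carry load, and we expect a different limit functional.

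It is known that hierarchy improves the resistance to buckling~\cite{Lakes}. The closest earlier works are the fractal struts and space frames of Farr, Mao and Rayneau-Kirkhope~\cite{Farr,FarrMao,RMF}, and the self-similar tensegrity columns of Skelton and de~Oliveira~\cite{Skelton}. These are particular designs, analyzed with beam and shell theory. For instance, the strut in~\cite{Farr} needs a volume of order $P\exp(c\sqrt{\log(1/P)})$ to carry a small force $P$. Farr and Mao point out that mathematical tools for finding the true optimum are lacking. For numerical optimization under~\eqref{eq:stable} we refer to~\cite{FerrariSigmund,TWS}.

The constant $8$ has a simple origin. A sandwich wall under a compressive force $P$ is stable against shear buckling if its shear stiffness exceeds $P$. This is the criterion of Engesser and Rosen~\cite{Timoshenko,Rosen}. Bars at $45^\circ$ supply this stiffness with a cross-section $4P/\Y$. One sandwich protects a range of wavelengths of ratio $\delta^{-1/2}$, and the total range has ratio $1/\e$. So $2\log(1/\e)/\log(1/\delta)\approx2/\kappa(\e)$ nested sandwiches are needed.

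The main difficulty is to show that no shape does better. In Section~\ref{sc:lower} we follow the effective shear modulus of an arbitrary shape from fine to coarse scales. At each scale, stability forces a certain shear stiffness along the members. Since the shape is thin, its members can slide past each other at a slightly coarser scale, and this stiffness is then lost. The sliding is produced by a convex potential, obtained from optimal transport and an obstacle problem, in coordinates stretched along the members. The sharp constant comes from this stretching. Sections~\ref{sc:wall} and~\ref{sc:upper} contain the construction.

\section{Preliminaries}

\subsection{Notation}
We write $\dpr{\cdot,\cdot}$ for the Frobenius product and $F^{\rm sym}$ for the symmetric part of $F$. The rows of $\nabla v$ are the gradients of the components of $v$. For symmetric $\tau$,
\begin{equation}\label{eq:norms}
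 |\tau|_1=\max_{-I\le Y\le I}\dpr{Y,\tau},\qquad
 |\tau|_-=\max_{0\le\Xi\le I}\bigl(-\dpr{\Xi,\tau}\bigr)=\tfrac12(|\tau|_1-\tr\tau).
\end{equation}
A \emph{frame} is an orthonormal basis $(q,k)$ of $\R^2$. By isotropy, for every frame and every symmetric $\xi$,
\begin{equation}\label{eq:young}
 \min_{a\in\R^2}\dpr{\Cbb(\xi+a\otimes k)^{\rm sym},(\xi+a\otimes k)^{\rm sym}}=\Y\,(\xi q\cdot q)^2 .
\end{equation}
We put $Z':=q\otimes q-k\otimes k$ and $Z'':=q\otimes k+k\otimes q$. For the standard frame these matrices are called $Z_1$ and $Z_2$. If $J$ is the rotation by $90^\circ$ and $\ell$ is any quadratic form, then
\begin{equation}\label{eq:frames}
 \ell(Z')+\ell(Z'')=\ell(Z_1)+\ell(Z_2),\qquad 2\,q\otimes k=Z''\pm J .
\end{equation}

\subsection{Maximal functions and partitions of unity}
Given a frame and $s\in(0,1]$, let $S:=s\,q\otimes q+k\otimes k$. Balls and distances for the norm $|Sx|$ are called \emph{$s$-balls} and \emph{$s$-distances}. Let $\mathrm M_s$ be the uncentered maximal operator over open $s$-balls, and let $\mathrm M:=\mathrm M_1$. Then
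\begin{equation}\label{eq:sandwich}
 s\,\mathrm M\le\mathrm M_s\le s^{-1}\mathrm M .
\end{equation}

\begin{lem}\label{lem:nested}
Let $O$ be bounded and open, and let $0<10\theta\le\theta'<1$. Put $U:=\{\mathrm M_s\one_O>\theta\}$ and $U':=\{\mathrm M_s\one_O>\theta'\}$, and let $d,d'$ be the $s$-distances to their complements. If $P$ is the $s$-ball with center $x\in U$ and radius $d(x)$, then
\[
 |U'\cap P|\le C\frac{\theta}{\theta'}|P|,\qquad d'(x)\le C\sqrt{\theta/\theta'}\,d(x),
\]
with an absolute constant $C$.
\end{lem}

\begin{proof}
We may take $s=1$. If a ball of radius at least $d(x)$ meets $P$, its triple contains a point outside $U$. So $O$ has density at most $9\theta<\theta'$ in that ball. Smaller balls that meet $P$ lie in $3P$, and $|O\cap3P|\le9\theta|P|$. The weak-type inequality for $\mathrm M\one_{O\cap3P}$ gives the first estimate. The second follows because $U'\cap P$ contains the ball of radius $d'(x)$ around $x$.
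\end{proof}

A \emph{cut-off} for an $s$-ball $Q$ of radius $\rho$ is a function $\zeta\in C_c^\infty(Q)$ with $|\zeta|\le1$ whose first and second derivatives in the variable $Sx$ are bounded by $C/\rho$ and $C/\rho^2$. Let $d\ge0$ be $1$-Lipschitz with bounded support, and let $\vartheta\le\frac18$. Then there are balls $D_l$ with centers $x_l$ and radii $\vartheta d(x_l)$, whose doubles have bounded overlap, and cut-offs $\zeta_l$ for them with $\sum_l\zeta_l^2=1$ on $\{d>0\}$. We call this a \emph{Whitney partition at scale $\vartheta d$}. The same holds for $s$-balls if $d$ is $1$-Lipschitz for the $s$-distance.

\subsection{A convex potential}
The next lemma combines two known ideas. Optimal transport is used to study small sets and divergence-free fields in~\cite{ACP,Serre}. Obstacle problems are used to prescribe a Hessian on a set in~\cite{LJL}.

\begin{lem}\label{lem:potential}
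Let $U\subset\R^2$ be bounded and open with $|U|=\pi R^2>0$. There is a convex function $\psi\in C^{1,1}(\R^2)$ such that
\[
 |\nabla\psi|\le R,\qquad \Delta\psi\le1\text{ in }\R^2,\qquad\Delta\psi=1\text{ in }U .
\]
In particular, $\psi$ is smooth in $U$ and $|\nabla^3\psi|\le C/\dist(\cdot,\R^2\setminus U)$ there.
\end{lem}

\begin{proof}
By the theorems of Brenier and McCann~\cite[Theorems~2.12 and~4.8]{Villani}, there is a convex $R$-Lipschitz function $\psi_0$ on $\R^2$ whose gradient carries the Lebesgue measure on $U$ to that on the disc of radius $R$. Its pointwise Hessian has determinant $1$ almost everywhere in $U$. Hence $\Delta\psi_0\ge1$ in $U$ in the sense of distributions.

Let $\mathcal S$ be the set of continuous functions $u\ge\psi_0$ with $\Delta u\le1$ in $\R^2$. It contains the convolution of $\psi_0$ with a wide even mollifier. Put $\psi:=\inf\mathcal S$. If $u,u'\in\mathcal S$ and $z\in\R^2$, then $u(\cdot+z)+R|z|$ and $\frac12(u(\cdot+z)+u'(\cdot-z))$ belong to $\mathcal S$. So $\psi$ is $R$-Lipschitz and convex. A continuous infimum of superharmonic functions is superharmonic, so $\Delta\psi\le1$. Therefore $0\le\nabla^2\psi\le I$.

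Let $D\Subset U$ be a disc, and let $u$ solve $\Delta u=1$ in $D$ with $u=\psi$ outside $D$. By comparison, $\psi_0\le u\le\psi$ and $u\in\mathcal S$. Thus $u=\psi$. Finally, $\nabla^2\psi$ is bounded and harmonic in $U$, which gives the last estimate.
\end{proof}

\subsection{Smooth stress fields}

\begin{lem}\label{lem:smooth}
Let $\lambda$ be a symmetric matrix-valued measure on $\overline\Omega$ with $-\dive\lambda=f$. There are symmetric fields $\lambda_n\in C^\infty(\overline\Omega)$, extended by zero, with $-\dive\lambda_n=f$ and such that $\lambda_n$, $|\lambda_n|_1$, $|\lambda_n|_-$ converge weakly* to $\lambda$, $|\lambda|_1$, $|\lambda|_-$.
\end{lem}

\begin{proof}
By elliptic regularity for the traction problem, the affine space $\mathcal Z$ of smooth solutions is not empty. By lower semicontinuity and~\eqref{eq:norms}, it suffices to find $\lambda_n\in\mathcal Z$ with $\lambda_n\to\lambda$ and $\limsup\int|\lambda_n|_1\le|\lambda|_1(\overline\Omega)$. By the bipolar theorem, this follows once we show, for all symmetric $\Xi\in C(\overline\Omega)$, that
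\begin{equation}\label{eq:bipolar}
 \inf_{\lambda'\in\mathcal Z}\int_\Omega|\lambda'|_1-\dpr{\Xi,\lambda'}\dd x\le|\lambda|_1(\overline\Omega)-\int\dpr{\Xi,\mathrm d\lambda}.
\end{equation}
Suppose that the infimum is finite. By the Hahn--Banach theorem there is $Y\in L^\infty(\Omega)$ with $-I\le Y\le I$ such that $\int\dpr{Y-\Xi,\lambda'}$ equals the infimum for all $\lambda'\in\mathcal Z$. The orthogonal projection of $L^2$ onto the symmetric gradients preserves $C^\infty(\overline\Omega)$. Hence the differences of elements of $\mathcal Z$ are dense in the orthogonal complement of the symmetric gradients. It follows that $Y-\Xi=e(u)$ for some $u$, and that the infimum equals $\int f\cdot u$.

By Korn's inequality in $L^4$, the function $u$ is continuous on $\overline\Omega$. Using a partition of unity, local inward translations and mollification, we find smooth $u_n\to u$ uniformly on $\overline\Omega$ such that $e(u_n)+\Xi$ has operator norm at most $1+o(1)$. Since $\int f\cdot u_n=\int\dpr{e(u_n),\mathrm d\lambda}$, we obtain~\eqref{eq:bipolar}.
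\end{proof}

\section{Lower bound}\label{sc:lower}

In this section $\delta=\delta_\e$ satisfies $\delta/\kappa(\e)\to\gamma\in(0,\infty)$. In particular,
\begin{equation}\label{eq:gamma}
 \delta\,\frac{\log(1/\e)}{\log(1/\delta)}\to\gamma .
\end{equation}
We prove that a shape that is stable under one stress is compliant under every stress.

\begin{prop}\label{prop:liminf}
Let $(\sigma_\e,\mu_\e),(\sigma_\e',\mu_\e)\in X_\e(\Omega)$ converge to $(\sigma,\mu)$ and $(\sigma',\mu)$, with $\int|\sigma_\e|^2+|\sigma_\e'|^2\dd\mu_\e$ bounded. If $(\sigma_\e,\mu_\e)$ is $\delta_\e$-stable, then $8\gamma|\sigma|_-\le\Y$ holds $\mu$-almost everywhere, and
\[
 \liminf_{\e\downarrow0}\int j^*(\sigma_\e')\dd\mu_\e\ge\int\frac{|\sigma'|_1^2}{2\,(\Y-8\gamma|\sigma|_-)}\dd\mu ,
\]
with the convention $0/0=0$.
\end{prop}

This will follow from a localized statement. Suppose that for each $\e$ we are given functions $m,\phi\in L^1(\R^2)$ and symmetric fields $T,T'$ with $0\le m\le\phi$ and $|T|+|T'|\le\phi$. We assume the following, with a constant $C_0$ independent of $\e$.
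\begin{enumerate}[(H1)]
\item The measure $\nu:=\phi\dd x+|\dive T|+|\dive T'|$ has mass at most $C_0$. Its support is a compact subset of a bounded open set $O$ with $|O|\le2\e$.
\item $T'$ vanishes where $m$ does, and $\mathcal E:=\int m\,j^*(T'/m)\dd x\le C_0$.
\item For all $v\in C_c^\infty(\R^2;\R^2)$ whose support has diameter at most $\delta^2$,
\[
 \int m\dpr{\Cbb e(v),e(v)}+\delta\dpr{\nabla v\,T,\nabla v}+\delta^2\phi|\nabla v|^2\dd x\ge0 .
\]
\end{enumerate}

\begin{prop}\label{prop:local}
Let $-I\le Y\le I$ and $0\le\Xi\le I$ be constant symmetric matrices. Under (H1)--(H3) there are numbers $\Phi=\Phi_\e\ge0$ such that, as $\e\downarrow0$,
\[
 \int\dpr{T',Y}\dd x\le\sqrt{2\mathcal E\Phi}+o(1),\qquad
 \Phi\le\Y\int m\dd x+8\gamma\int\dpr{T,\Xi}\dd x+o(1).
\]
\end{prop}

We fix $\eta\in(0,1)$ and a large integer $N$, and we put $\alpha:=1/N$. Throughout the proof, $C$ may depend on $\eta,C_0,\gamma,\Cbb$, but not on $\alpha$ or $\e$. The parameter $\e$ is small in terms of $\eta$ and $\alpha$.

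\subsection{Correctors}
We use correctors with a zeroth-order term, as in~\cite{PV}, and control them by the drop of the energy between scales, as in~\cite{AS}. For $F\in\R^{2\times2}$ let
\[
 \Lb(F):=m\dpr{\Cbb F^{\rm sym},F^{\rm sym}}+\eta\phi|F|^2 ,
\]
and write $\Lb(F,F')$ for the associated bilinear form. Let $\Hc$ be the closure of the set of pairs $(w,\nabla w)$, $w\in C_c^\infty(\R^2;\R^2)$, in $L^2(\nu)\times L^2(\phi\dd x)$. We denote its elements by $w$. They can be multiplied by functions that are smooth near $\supp\nu$, according to the Leibniz rule. By continuity, they can be integrated by parts against $T$ and $T'$, and (H3) holds for sums of such products if the smooth factors are supported in a common set of diameter at most $\delta^2$.

A \emph{scale} is a Borel function $r$ on $\supp\nu$ with $0<\inf r\le\sup r\le1$. We define
\[
 \Fc_r(F):=\min_{w\in\Hc}\ \int\Lb(F+\nabla w)\dd x+\int\frac{|w|^2}{r^2}\dd\nu\ \le\int\Lb(F)\dd x .
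\]
The minimizer $w[F]$ is linear in $F$. We write $|w|$ for the pointwise norm of this linear map, and we put
\[
 X[F]:=F+\nabla w[F],\qquad\Ab(F):=\Lb(X[F]),\qquad\Ac:=\sum_F\Ab(F).
\]
Here and below, sums over $F$ run through an orthonormal basis of $\R^{2\times2}$. Note that $\int\Ac\dd x\le C$. For a smooth matrix field $F(x)$,
\begin{equation}\label{eq:modulate}
 F+\nabla\bigl(w[F]\bigr)=X[F]+O(|w||\nabla F|).
\end{equation}
Given a frame, we also put $\Kc:=\Ab(q\otimes k)+\Ab(k\otimes k)$.

Let $r'\ge2r$ be a coarser scale, with associated objects $w'$ and $X'$. We define the \emph{loss} $\ell(F):=\Lb(X[F]-X'[F])$. Since $w'[F]$ is a minimizer,
\begin{equation}\label{eq:drop}
 \Fc_r(F)-\Fc_{r'}(F)=\int\ell(F)\dd x+\int\frac{|w[F]-w'[F]|^2}{r'^2}+|w[F]|^2\Bigl(\frac1{r^2}-\frac1{r'^2}\Bigr)\dd\nu .
\end{equation}
Consequently, the measure
\[
 \Dc:=\sum_F\ell(F)\dd x+\Bigl(\frac{|w|^2}{r^2}+\frac{|w'|^2}{r'^2}\Bigr)\nu
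 \quad\text{satisfies}\quad\Dc(\R^2)\le C\sum_F\bigl(\Fc_r(F)-\Fc_{r'}(F)\bigr).
\]

\begin{lem}\label{lem:weights}
Let $g$ be smooth near $\supp\nu$ and supported in $V$, with $|g|\le C$ and $|\nabla g|\le C/r$. Let $|F|\le C$. Then
\begin{align}
 \Bigl|\int g\dpr{T,F-X[F]}\dd x\Bigr|&\le C\,\nu(V)^{1/2}\Dc(V)^{1/2},\label{eq:w1}\\
 \Bigl|\int g\dpr{T,F}\dd x\Bigr|&\le C\,\nu(V)^{1/2}\Bigl(\int g^2\Ab(F)\dd x+\Dc(V)\Bigr)^{1/2},\label{eq:w2}
\end{align}
and the same holds for $T'$. If $g\ge0$, then
\begin{equation}\label{eq:w3}
 \int g\,\Ab(F)\dd x\le\int g\,\Lb(F)\dd x+C\Bigl(\int_V\Ac\dd x\Bigr)^{1/2}\Dc(V)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
An integration by parts bounds the left-hand side of~\eqref{eq:w1} by $C\int_V|w|/r\dd\nu$. This gives~\eqref{eq:w1}, and~\eqref{eq:w2} follows since $|T|\le\phi$ and $\eta\phi|X[F]|^2\le\Ab(F)$. Testing the Euler--Lagrange equation of $w[F]$ with $g\,w[F]$ gives
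\[
 \int g\,\Ab(F)\dd x\le\int g\,\Lb(X[F],F)\dd x+C\int_V(\phi\Ac)^{1/2}\frac{|w|}r\dd x .
\]
Young's inequality now yields~\eqref{eq:w3}.
\end{proof}

\subsection{Sliding and buckling}
Let $Q$ be an $s$-ball of radius $\rho$, and let $\vartheta\le\frac18$. Let $U\supset\supp\nu$ be open, and let $d$ be the $s$-distance to its complement. Assume that
\begin{equation}\label{eq:sparse}
 |U\cap2Q|\le\vartheta^2|2Q| .
\end{equation}
Let $\psi$ be the potential of the set $S(U\cap2Q)$ from Lemma~\ref{lem:potential}, and put $H(x):=\nabla^2\psi(Sx)$. Then $|\nabla\psi|\le2\vartheta\rho$. An $s$-ball contained in $U\cap2Q$ has radius at most $2\vartheta\rho$, and so
\begin{equation}\label{eq:H}
 d\le2\vartheta\rho,\qquad H\ge0,\qquad\tr H=1,\qquad|\nabla H|\le C/d\qquad\text{on }U\cap\tfrac32Q .
\end{equation}
The first lemma says that stiffness across a thin set is lost on passing to a coarser scale.

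\begin{lem}\label{lem:slide}
Assume~\eqref{eq:sparse} and that $r\le\vartheta\min\{d,r'\}$ on $Q\cap\supp\nu$. For a unit vector $a$, define the symmetric matrix fields $A$ and $D$ by
\[
 Ap\cdot p:=\Ab(a\otimes Sp),\qquad Dp\cdot p:=\ell(a\otimes Sp).
\]
Then, for every cut-off $\zeta$ for $Q$,
\[
 \int\zeta^2\tr(AH)\dd x\le\int\zeta^2\tr D\dd x+C\vartheta\,\mathrm{Err},\qquad
 \mathrm{Err}:=\int_Q\tr A\dd x+\Dc(Q)+\int_Q\frac{\rho^2}{r'^2}\dd\nu .
\]
\end{lem}

\begin{proof}
For $i=1,2$, let $F_i:=a\otimes Se_i$ and $\chi_i(x):=\zeta^2(x)\,\partial_i\psi(Sx)$. On $U$ we have $\nabla\chi_i=Sp_i$, where $p_i=\zeta^2He_i+O(\vartheta)$ and $|\nabla p_i|\le C/d$. By~\eqref{eq:modulate}, the field $v_i:=a\chi_i+w[a\otimes Sp_i]$ vanishes outside $Q$ and satisfies
\[
 \nabla v_i=X[a\otimes Sp_i]+O(\vartheta|w|/r),\qquad|v_i|\le C(\vartheta\rho+|w|).
\]
We test the Euler--Lagrange equation of $w'[F_i]$ with $v_i$. We have $\sum_i\Lb(X'[F_i])\le2\tr A+2\tr D$, and
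\[
 \frac{|w'||v_i|}{r'^2}\le C\vartheta\Bigl(\frac{|w'|^2}{r'^2}+\frac{\rho^2}{r'^2}+\frac{|w|^2}{r^2}\Bigr).
\]
Therefore
\[
 \Bigl|\sum_i\int\zeta^2\,\Lb\bigl(X'[F_i],X[a\otimes SHe_i]\bigr)\dd x\Bigr|\le C\vartheta\,\mathrm{Err}.
\]
The sum over $i$ may be computed pointwise in an eigenbasis of $H$. Writing $X'=X-(X-X')$ and using Young's inequality, we see that the integrand is at least $\frac12\zeta^2(\tr(AH)-\tr(DH))$. Since $\tr(DH)\le\tr D$, the claim follows.
\end{proof}

The second lemma says that stability requires shear stiffness.

\begin{lem}\label{lem:buckle}
Let $\zeta$ be a cut-off for a Euclidean disc $D$ of radius $R\le\delta^2/2$. Let $\delta\le\vartheta\le1$, and assume that $r\le C\vartheta^2R$ on $D\cap\supp\nu$. Then, for every frame and every $p$ with $|p|\le1$,
\[
 -\delta(p\cdot k)^2\!\int\zeta^2\tr T\dd x\le\int\zeta^2\Ab(q\otimes p)\dd x+C\vartheta\Bigl(\int_D\Ab(q\otimes p)+\Kc\dd x+\Dc(D)+\delta\nu(D)\Bigr).
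\]
\end{lem}

\begin{proof}
Inequality (H3) extends to complex-valued fields, with Hermitian forms. Let
\[
 g:=\vartheta R\,\zeta\exp\Bigl(\frac{\mathrm i\,q\cdot x}{\vartheta R}\Bigr),\qquad
 v:=g\,p+w\bigl[\partial_qg\;q\otimes p+\partial_kg\;p\otimes k\bigr].
\]
Then $|\partial_qg|^2=\zeta^2+O(\vartheta^2)$, $|\partial_kg|\le C\vartheta$ and $|\nabla^2g|\le C/(\vartheta R)$. By~\eqref{eq:modulate} we have $\nabla v=W+W'$, where
\[
 W:=\partial_qg\,(p\otimes q-q\otimes p),\qquad
 W'=\partial_qg\,X[q\otimes p]+\partial_kg\,X[p\otimes k]+O(\vartheta|w|/r).
\]
The matrix $W$ is skew, and $\dpr{WT,W}=|\partial_qg|^2(p\cdot k)^2\tr T$. The remaining terms in $\delta\dpr{\nabla v\,T,\nabla v}+\delta^2\phi|\nabla v|^2$ are bounded by
\[
 C\phi\bigl(\delta^2+\delta|W'|+\delta|W'|^2\bigr)\le\eta\phi|W'|^2+C\delta^2\phi .
\]
Thus (H3) gives
\[
 0\le\int_D\Lb(W')+\delta|\partial_qg|^2(p\cdot k)^2\tr T+C\delta^2\phi\dd x .
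\]
It remains to expand $\Lb(W')$ and to note that $\Ab(p\otimes k)\le C\Kc$.
\end{proof}

\subsection{The sequence of scales}
For $u\ge0$ with $\e^{1-\alpha}\delta^{-u}<1$, we put
\[
 U(u):=\{\mathrm M\one_O>\e^{1-\alpha}\delta^{-u}\}\supset O,\qquad\varrho_u:=\dist(\cdot,\R^2\setminus U(u)).
\]
By the weak-type inequality, $\varrho_u\le C\e^{\alpha/2}$. By Lemma~\ref{lem:nested}, $\varrho_{u+u'}\le C\delta^{u'/2}\varrho_u$ for $u'\ge1$. Let $u_b:=b\,(N/2+13)$, and let $B$ be the largest $b$ for which $U(u_b)$ is defined. By~\eqref{eq:gamma},
\begin{equation}\label{eq:count}
 \delta NB\to\frac{(1-\alpha)N}{N/2+13}\,\gamma=2\gamma+O(\alpha).
\end{equation}
The range between the scales $\varrho_{u_b}$ and $\varrho_{u_{b+1}}$ is called the \emph{block} $b$, for $0\le b<B$. The numbers
\[
 \Delta_b:=\sum_F\bigl(\Fc_{\varrho_{u_{b+1}}}(F)-\Fc_{\varrho_{u_b}}(F)\bigr)\ge0\qquad\text{satisfy}\qquad\sum_b\Delta_b\le C .
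\]
We now fix a block, write $u=u_b$, and insert $N+1$ further scales into it.

\emph{Frames.} Take a Whitney partition $(Q,\zeta_Q)$ at scale $\varrho_u/8$. By Lemma~\ref{lem:nested}, each $Q$ satisfies~\eqref{eq:sparse} with $s=1$, $U=U(u+3)$ and $\vartheta=\delta$. Let $H_Q$ be the corresponding Hessians, and put $\bar H:=\sum_Q\zeta_Q^2H_Q$. On $U(u+3)$ we have $\bar H\ge0$, $\tr\bar H=1$ and $|\nabla\bar H|\le C/\varrho_{u+3}$.

Consider a translate of the dyadic grid. Its maximal squares $\Sigma$ with side at most $\delta\inf_\Sigma\varrho_{u+3}$ are called \emph{tiles}. They partition $U(u+3)$, and the tile containing $x$ has side between $\delta\varrho_{u+3}(x)/3$ and $\delta\varrho_{u+3}(x)$. Let $0\le\zeta_\Sigma\le1$ be a standard smooth function that vanishes outside the concentric square $(1-\alpha)\Sigma$ and equals $1$ on $(1-2\alpha)\Sigma$. For each $x$, only two side lengths are possible. Averaging over the translates, we therefore find a grid for which
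\begin{equation}\label{eq:cover}
 \int\Bigl(1-\sum_\Sigma\zeta_\Sigma^2\Bigr)\dd\nu\le C\alpha .
\end{equation}
On each tile we fix a frame $(q,k)$, where $k$ is an eigenvector for the larger eigenvalue of $\bar H$ at the center. Then
\begin{equation}\label{eq:frame}
 \bar H\ge\tfrac12\,k\otimes k-C\delta I\qquad\text{on }\Sigma .
\end{equation}

\emph{Stretched scales.} From now on,
\[
 s:=\alpha^{-2}\sqrt\delta,\qquad\vartheta:=\alpha^6 .
\]
Given a tile and its frame, let
\[
 U_i:=\bigl\{\mathrm M_s\one_O>\e^{1-\alpha}\delta^{-u-9-i(1/2+\alpha)}\bigr\}\supset O,\qquad i=0,\dots,N,
\]
and let $d_i$ be the $s$-distance to the complement of $U_i$. On this tile we put $r_i:=\vartheta^3d_i$. This defines scales $r_0,\dots,r_N$ on $\supp\nu$. By~\eqref{eq:sandwich} and $s\ge\sqrt\delta$, we have $d_0\le\varrho_{u+17/2}$ and $d_N\ge\sqrt\delta\,\varrho_{u+N/2+21/2}$. Together with Lemma~\ref{lem:nested}, this gives
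\begin{equation}\label{eq:ratios}
 d_0\le C\delta^{11/4}\varrho_{u+3},\qquad d_i\le C\delta^{1/4}d_{i-1},\qquad\varrho_{u_{b+1}}\le C\delta^{3/4}d_N .
\end{equation}
So each of the scales $r_{-1}:=\varrho_u,\ r_0,\dots,r_N,\ \varrho_{u_{b+1}}$ is at most half of the preceding one.

We write $X_i,\Ab_i,\Ac_i,\Kc_i$ for the objects belonging to $r_i$, where $\Kc_i$ refers to the frame of the tile. We write $\ell_i,\Dc_i$ for those belonging to the pair $(r_i,r_{i-1})$. Errors will be measured by
\[
 \Rc_i:=\Kc_i\dd x+\Dc_i+\delta(\nu+\Ac_i\dd x).
\]

\begin{lem}\label{lem:soft}
For $i=0,\dots,N$ we have $\Rc_i(\R^2)\le C(\Delta_b+\delta)$.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:slide} to the balls $Q$ used to define $\bar H$, with $s=1$, $\vartheta=\delta$, $r=r_0$, $r'=\varrho_u$, and $a=e_1,e_2$. Summing over $Q$ and using~\eqref{eq:frame}, we obtain $\int\Kc_0\dd x\le C(\Delta_b+\delta)$. By~\eqref{eq:drop}, $\int\Lb(X_i[F]-X_0[F])\dd x\le C\Delta_b|F|^2$. So the same bound holds for $\Kc_i$. The other terms of $\Rc_i$ have already been estimated.
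\end{proof}

The next lemma is the key step. It shows that each passage from $r_i$ to $r_{i-1}$ loses as much shear stiffness as stability demands.

\begin{lem}\label{lem:key}
For every tile $\Sigma$ and $i=1,\dots,N$,
\[
 -\delta\int\zeta_\Sigma^2\tr T\dd x\le\int_\Sigma\ell_i(q\otimes k)\dd x+C\alpha^2\Rc_i(\Sigma)+C\alpha\delta\,\nu(\Sigma).
\]
\end{lem}

\begin{proof}
\emph{Step 1: Good balls.} Let $Q$ be an $s$-ball with $2Q\subset\Sigma$ whose radius is at most $C\sqrt\delta\inf_Qr_{i-1}$. Call $Q$ \emph{good} if~\eqref{eq:sparse} holds with $U=U_i$. We claim that, for a cut-off $\zeta$ for a good ball,
\begin{equation}\label{eq:good}
 -\delta\int\zeta^2\tr T\dd x\le\int\zeta^2\ell_i(q\otimes k)\dd x+C\alpha^2\Rc_i(2Q).
\end{equation}
Let $H,A,D$ be as in Lemma~\ref{lem:slide}, with $a=q$. Then
\[
 \vartheta\tr A\le C\alpha^6\bigl(\Kc_i+s^2\Ac_i\bigr)\le C\alpha^2(\Kc_i+\delta\Ac_i),\qquad
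 \tr D=\ell_i(q\otimes k)+s^2\ell_i(q\otimes q).
\]
So that lemma gives
\begin{equation}\label{eq:good1}
 \int\zeta^2\tr(AH)\dd x\le\int\zeta^2\ell_i(q\otimes k)\dd x+C\alpha^2\Rc_i(Q).
\end{equation}

The function $d_i$ is also $1$-Lipschitz for the Euclidean distance. Take a Whitney partition by Euclidean discs $(D_l,\zeta_l)$ at scale $\vartheta d_i$. By~\eqref{eq:H}, each $D_l$ that meets $Q$ lies in $\frac32Q$, the product $\zeta\zeta_l$ is a cut-off for it, and $H=H(x_l)+O(\vartheta)$ on it. Let $\tilde p$ be a unit vector and $p:=S\tilde p$. With $g:=(\zeta\zeta_l)^2$, Lemma~\ref{lem:buckle} gives
\[
 -\delta\bigl(1-(\tilde p\cdot q)^2\bigr)\int g\tr T\dd x\le\int g\,A\tilde p\cdot\tilde p\dd x+C\alpha^2\Rc_i(D_l).
\]
To remove the term $(\tilde p\cdot q)^2$, we apply~\eqref{eq:w2} to the matrix
\[
 s(\tilde p\cdot q)I=q\otimes p-(p\cdot k)\,q\otimes k+s(\tilde p\cdot q)\,k\otimes k .
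\]
Since $\delta/s=\alpha^2\sqrt\delta$, we obtain
\begin{align*}
 \delta|\tilde p\cdot q|\,\Bigl|\int g\tr T\dd x\Bigr|
 &\le C\alpha^2\bigl(\delta\nu(D_l)\bigr)^{1/2}\Bigl(\int g\,A\tilde p\cdot\tilde p\dd x+\Rc_i(D_l)\Bigr)^{1/2}\\
 &\le C\alpha^2\Bigl(\int g\,A\tilde p\cdot\tilde p\dd x+\Rc_i(D_l)\Bigr).
\end{align*}
We add the two inequalities and average over the eigenvectors $\tilde p$ of $H(x_l)$, with the eigenvalues as weights. Summing over $l$ then gives
\[
 -\delta\int\zeta^2\tr T\dd x\le(1+C\alpha^2)\int\zeta^2\tr(AH)\dd x+C\alpha^2\Rc_i(2Q).
\]
Together with~\eqref{eq:good1}, this proves~\eqref{eq:good}.

\emph{Step 2: Bad balls occupy few columns.} Take a Whitney partition by $s$-balls $(P,\zeta_P)$ at scale $d_{i-1}/8$. Fix a ball $P$ that meets $\supp\zeta_\Sigma$, and let $d_P$ be the value of $d_{i-1}$ at its center. By~\eqref{eq:ratios}, $2P\subset\Sigma$, and $\zeta:=\zeta_\Sigma\zeta_P$ is a cut-off for $P$. Put
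\[
 \rho:=\sqrt\delta\,\vartheta^3d_P,\qquad y_1:=s\,q\cdot x,\qquad y_2:=k\cdot x .
\]
Choose $\Theta\in C_c^\infty(-1,1)$ with $\sum_{n\in\Z}\Theta^2(\cdot-n)=1$. The functions
\[
 \zeta_{n_1n_2}:=\zeta\,\Theta(y_1/\rho-n_1)\,\Theta(y_2/\rho-n_2)
\]
are cut-offs for $s$-balls of radius $2\rho$, and their squares add up to $\zeta^2$. We discard those that vanish identically. By Lemma~\ref{lem:nested}, $U_i$ has density at most $C\delta^{1/2+\alpha}$ in $2P$. So at most $C\delta^{1/2+\alpha}d_P^2/(\vartheta\rho)^2$ of these balls are not good. Let $c(y_1)$ be the sum of $\Theta^2(y_1/\rho-n_1)$ over their indices $n_1$, each index counted once. Then $0\le c\le1$ and
\begin{equation}\label{eq:columns}
 \int c\dd y_1\le C\delta^{1/2+\alpha}\frac{d_P^2}{\vartheta^2\rho}=C\vartheta^{-5}\delta^\alpha d_P\le\alpha d_P .
\end{equation}
Summing~\eqref{eq:good} over the remaining indices $n_1$ and all $n_2$, we find
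\begin{equation}\label{eq:goodsum}
 -\delta\int\zeta^2(1-c)\tr T\dd x\le\int\zeta^2\ell_i(q\otimes k)\dd x+C\alpha^2\Rc_i(2P).
\end{equation}

\emph{Step 3: These columns carry little stress.} Write $T_{qq},T_{qk},T_{kk}$ for the components of $T$ in the frame. By~\eqref{eq:ratios}, $|\nabla(\zeta^2c)|\le C(1/d_P+s/\rho)\le1/r_i$ on $P$. So~\eqref{eq:w2} gives
\[
 \delta\Bigl|\int\zeta^2c\,T_{kk}\dd x\Bigr|\le C\delta\,\nu(P)^{1/2}\Rc_i(P)^{1/2}\le C\sqrt\delta\,\Rc_i(P).
\]
Let $\Gamma$ be the function of $q\cdot x$ with $\nabla\Gamma=c\,q$ that vanishes at $-\infty$. By~\eqref{eq:columns}, $0\le\Gamma\le\alpha d_P/s\le\alpha$. Testing $\dive T$ with $\zeta^2\Gamma q$, we get
\[
 \Bigl|\int\zeta^2c\,T_{qq}+\Gamma\,\partial_q(\zeta^2)\,T_{qq}+\Gamma\,\partial_k(\zeta^2)\,T_{qk}\dd x\Bigr|\le\alpha\,\nu(P).
\]
Here $|\Gamma\partial_q(\zeta^2)|\le C\alpha$. Moreover, $g:=s\Gamma\partial_k(\zeta^2)$ satisfies $|g|\le C$ and $|\nabla g|\le C/d_P$. By~\eqref{eq:w2}, the last term therefore contributes at most $Cs^{-1}\nu(P)^{1/2}\Rc_i(P)^{1/2}$. Using $\delta/s=\alpha^2\sqrt\delta$ once more, we conclude that
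\[
 \delta\Bigl|\int\zeta^2c\tr T\dd x\Bigr|\le C\alpha\delta\,\nu(P)+C\alpha^2\Rc_i(P).
\]
We add this to~\eqref{eq:goodsum} and sum over $P$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $\Phi_b:=\Fc_{r_0}(Z_1)+\Fc_{r_0}(Z_2)$, with the scale $r_0$ of block $b$, and let $t_b:=(\Delta_b+\delta)^{1/2}$. We use $C_1$ for constants that do not depend on $\eta$. Thus $0\le\Phi_b\le C_1$.

A symmetric matrix $F$ with $Fq\cdot q=0$ is the symmetric part of some $a\otimes k$. If we choose such a matrix $F_\Sigma$ on each tile, with $|F_\Sigma|\le C$, then~\eqref{eq:w2} and Lemma~\ref{lem:soft} give
\begin{equation}\label{eq:uniaxial}
 \sum_\Sigma\Bigl|\int\zeta_\Sigma^2\dpr{T,F_\Sigma}\dd x\Bigr|\le Ct_b ,
\end{equation}
and the same holds for $T'$.

\emph{Step 1: $\Phi_b$ is bounded by the mass.} By~\eqref{eq:frames}, on each tile
\[
 \Ab_0(Z_1)+\Ab_0(Z_2)=\Ab_0(Z')+\Ab_0(Z'').
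\]
Adding bounded matrices $a\otimes k$ to $Z'$ and $Z''$ changes the right-hand side by at most $C(\Ac_0\Kc_0)^{1/2}$. We choose them optimally in~\eqref{eq:young}, which gives the values $\Y$ and $0$. Now apply~\eqref{eq:w3} to these matrices with $g=\zeta_\Sigma^2$, and to $Z_1,Z_2$ with $g=1-\sum_\Sigma\zeta_\Sigma^2$. The zeroth-order terms in $\Phi_b$ are at most $C\Delta_b$. With~\eqref{eq:cover} and Lemma~\ref{lem:soft}, we obtain
\begin{equation}\label{eq:c1}
 \Phi_b\le\Y\int m\dd x+C_1\eta+C(\alpha+t_b).
\end{equation}

\emph{Step 2: $\Phi_b$ bounds the stiffness.} Apply~\eqref{eq:uniaxial} for $T'$ to $Y-(Yq\cdot q)Z'$. Together with~\eqref{eq:cover} and~\eqref{eq:w1}, this gives
\[
 \int\dpr{T',Y}\dd x=\sum_\Sigma(Yq\cdot q)\int\zeta_\Sigma^2\dpr{T',X_0[Z']}\dd x+O(\alpha+t_b).
\]
Since $T'$ is symmetric, the Cauchy--Schwarz inequality and~\eqref{eq:frames} yield
\begin{equation}\label{eq:c2}
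 \int\dpr{T',Y}\dd x\le\sqrt{2\mathcal E\Phi_b}+C(\alpha+t_b).
\end{equation}

\emph{Step 3: The total loss.} Since $\sum_b\Delta_b\le C$ and $B\to\infty$, there are blocks $b_1\le\sqrt B$ and $b_2\ge B-\sqrt B$ with $t_{b_1},t_{b_2}\to0$. Multiply the inequality of Lemma~\ref{lem:key} by $\Xi q\cdot q\in[0,1]$, and sum over the tiles and over $i$. Using~\eqref{eq:uniaxial} for $\Xi-(\Xi q\cdot q)I$, together with~\eqref{eq:cover} and Lemma~\ref{lem:soft}, we get
\[
 -\delta N\int\dpr{T,\Xi}\dd x\le\sum_{i=1}^N\int\ell_i(q\otimes k)\dd x+C\alpha(\Delta_b+\delta)+C\delta N(\alpha+t_b).
\]
We sum this over $b_1\le b<b_2$. By~\eqref{eq:count} and $\sum_bt_b\le C\sqrt B$, the error terms add up to $C\alpha+o(1)$. By~\eqref{eq:frames},
\[
 4\,\ell_i(q\otimes k)\le(1+\sqrt\eta)\bigl(\ell_i(Z_1)+\ell_i(Z_2)\bigr)+(1+1/\sqrt\eta)\,\ell_i(J).
\]
By~\eqref{eq:drop}, the integrals of $\ell_i(Z_1)+\ell_i(Z_2)$ add up to at most $\Phi_{b_2}-\Phi_{b_1}$. Those of $\ell_i(J)$ add up to at most $\int\Lb(J)\dd x\le2C_0\eta$. In view of~\eqref{eq:count},
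\[
 -8\gamma\int\dpr{T,\Xi}\dd x\le\Phi_{b_2}-\Phi_{b_1}+C_1\sqrt\eta+C\alpha+o(1).
\]
We combine this with~\eqref{eq:c1} for $b_2$ and~\eqref{eq:c2} for $b_1$. This proves the claim for $\Phi:=\Phi_{b_1}$, up to errors $C_1\sqrt\eta+C\alpha$. Finally, we let $\alpha\downarrow0$ and then $\eta\downarrow0$, and use a diagonal argument.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:liminf}]
We first remove the side condition in~\eqref{eq:stable}. Suppose that the form in~\eqref{eq:stable} is negative at some $v_0\in C_c^\infty(\R^2;\R^2)$ whose support has diameter at most $\delta^2$. Then $\int_\Omega\curl v_0\neq0$. If $v$ is supported away from $\supp v_0$, some combination $v+cv_0$ satisfies the side condition, and so the form is nonnegative at $v$. After passing to a subsequence, there is therefore a point $x_*$ with the following property. For small $\e$, the form is nonnegative at all $v$ whose support has diameter at most $\delta^2$ and meets a given compact subset of $\R^2\setminus\{x_*\}$.

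Let $0\le\varphi\in C_c^\infty(\R^2\setminus\{x_*\})$. Identifying $\mu_\e$ with its density, we put
\[
 m:=\varphi\mu_\e,\qquad T:=m\sigma_\e,\qquad T':=m\sigma_\e',\qquad\phi:=C_\varphi(1+|\sigma_\e|+|\sigma_\e'|)\mu_\e .
\]
Then (H1) and (H2) hold. Since $\varphi$ varies by $O(\delta^2)$ on the supports in question, (H3) holds if $C_\varphi$ is large enough.

We may assume that $j^*(\sigma_\e')\mu_\e$ converges weakly* to a measure $\mathsf e$, whose mass is the lower limit in the statement. Proposition~\ref{prop:local}, applied to $\pm Y$, gives
\[
 \int\varphi\,(\Y+8\gamma\dpr{\sigma,\Xi})\dd\mu\ge0,\qquad
 \Bigl(\int\varphi\dpr{\sigma',Y}\dd\mu\Bigr)^2\le2\int\varphi\dd\mathsf e\ \int\varphi\,(\Y+8\gamma\dpr{\sigma,\Xi})\dd\mu .
\]
We differentiate with respect to $\mu$ and let $Y$ and $\Xi$ run through countable dense sets. By~\eqref{eq:norms},
\[
 8\gamma|\sigma|_-\le\Y,\qquad|\sigma'|_1^2\le2\,\frac{\mathrm d\mathsf e}{\mathrm d\mu}\,(\Y-8\gamma|\sigma|_-)\qquad\mu\text{-a.e. on }\R^2\setminus\{x_*\}.
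\]
A matrix-valued measure whose divergence is a measure has no atoms. So $\sigma$ and $\sigma'$ vanish at $x_*$ if $\mu(\{x_*\})>0$. The proposition follows.
\end{proof}

\section{Braced walls}\label{sc:wall}

Fix $\alpha\in(0,\frac14)$. Let $\beta>0$ be small, let $\rho\in[\beta^{1/2-\alpha},2\beta^{1/2-\alpha}]$, and let $G\ge1$ be an integer. We build a Cantor set as follows. The interval of level $0$ is $[0,\rho]$. Each interval of level $j<G$ contains two intervals of level $j+1$, placed at its ends and shorter by the factor $\rho$. Let $K$ be the union of the intervals of level $G$. The components of $\R\times K$ are called \emph{chords}; they will carry the load.

A \emph{gap} $J=(y_0,y_1)$ is the middle part removed from an interval $I$ of level $j<G$. We put $h_J:=|J|$ and $b_J:=\beta|K\cap I|/h_J\le\beta$. Then
\begin{equation}\label{eq:wallmass}
 |K|=\rho\,(2\rho)^G,\qquad\sum_Jb_Jh_J=G\beta|K| .
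\end{equation}
Each gap will be crossed by bars in the directions $(\pm1,1)$, with total density $b_J$. For a displacement $V$ of the chords we define
\[
 [V]_J^\pm(x):=\bigl(V(x\pm h_J,y_1)-V(x,y_0)\bigr)\cdot(\pm1,1)
\]
and
\[
 \Bc(V):=\sum_{J,\pm}\frac{b_J}{8h_J}\int_\R\bigl|[V]_J^\pm\bigr|^2\dd x,\qquad\Wc(V):=\int_{\R\times K}|e(V)|^2 .
\]
Fix an even mollifier $\varsigma\in C_c^\infty(-1,1)$ whose Fourier transform takes values in $[0,1]$. It acts on the variable $x$.

\begin{lem}\label{lem:wall}
Let $V$ be smooth and equal to a rigid motion on each of the sets $\{x>x_0\}$ and $\{x<-x_0\}$, for some $x_0$. Then
\[
 \beta\int_{\R\times K}\bigl|\partial_x(V-\varsigma*V)\bigr|^2\le(4+o(1))\,\Bc(V)+o(1)\,\Wc(V),
\]
where $o(1)\to0$ as $\beta\downarrow0$, uniformly in $G$ and $V$.
\end{lem}

\begin{proof}
We take the Fourier transform in $x$ and fix a frequency $\xi\ne0$. For an interval $I$, let $\Bc_I$ and $\Wc_I$ be the contributions to $\Bc$ and $\Wc$, at this frequency, of the gaps and chords in $I$. Write $h:=|I|$ and $m:=|K\cap I|$. The functions
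\[
 u_\pm(y):=\mathrm e^{\pm\mathrm i\xi y}\bigl(\widehat V_2\pm\widehat V_1\bigr)(\xi,y)
\]
satisfy $|u_\pm'|\le2|\widehat{e(V)}|$ on $K$. Their jumps across a gap $J$ have the same modulus as the transform of $[V]_J^\pm$.

Let $I$ have level $j<G$, and suppose that $|\xi|h\le\beta^{\alpha/2}$. We have
\[
 \sum_{J\subset I}\frac{h_J}{b_J}\le\frac{h^2}{\beta m}\sum_{l\ge0}(2\rho)^{2l}.
\]
Let $\mathrm{osc}$ be the sum of the oscillations of $u_+$ and $u_-$ on $K\cap I$. The Cauchy--Schwarz inequality gives
\[
 \mathrm{osc}\le(4+o(1))\,h\sqrt{\frac{\Bc_I}{\beta m}}+C\sqrt{m\Wc_I}.
\]
Since $\int_{K\cap I}\xi^2|\widehat V_1|^2\le\Wc_I$, the two subintervals of level $j+1$ contain points $y',y''\in K$ at which $|\widehat V_1|\le C\sqrt{\Wc_I/(m\xi^2)}$. We evaluate the identity $2\widehat V_1=\mathrm e^{-\mathrm i\xi y}u_+-\mathrm e^{\mathrm i\xi y}u_-$ at these two points and eliminate one of $u_\pm(y')$. This gives
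\[
 2\,|\sin\xi(y''-y')|\,|u_\pm(y')|\le\mathrm{osc}+C\sqrt{\frac{\Wc_I}{m\xi^2}} .
\]
Here $|\sin\xi(y''-y')|=(1+o(1))|\xi|h$. On $K\cap I$ we have $|\widehat V|\le\max_\pm|u_\pm(y')|+\mathrm{osc}$. Hence
\begin{equation}\label{eq:onelevel}
 \Bigl(\int_{K\cap I}\xi^2|\widehat V|^2\dd y\Bigr)^{1/2}\le(2+o(1))\sqrt{\frac{\Bc_I}\beta}+\frac{C}{|\xi|h}\sqrt{\Wc_I}.
\end{equation}
The same argument applies to an interval $I\subset K$ with $|\xi|h\le1$, if $y'$ and $y''$ are taken in its first and last thirds. It then gives~\eqref{eq:onelevel} without the term $\Bc_I$.

Let $j<G$ be the first level with $|\xi|h\le\beta^{\alpha/2}$, and use~\eqref{eq:onelevel} on all intervals of that level. If $j\ge1$, then $|\xi|h\ge\rho\beta^{\alpha/2}\ge\beta^{1/2-\alpha/2}$. If $j=0$, then $|1-\widehat\varsigma(\xi)|/(|\xi|h)\le C/\rho$. If there is no such level, we divide $K$ into intervals with $\beta^{1/2-\alpha/2}\le|\xi|h\le1$. In every case,
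\[
 \frac{|1-\widehat\varsigma(\xi)|}{|\xi|h}=o(\beta^{-1/2}),\qquad|1-\widehat\varsigma(\xi)|\le1 .
\]
We square, sum over the intervals and integrate in $\xi$. The function $V-\varsigma*V$ has compact support in $x$, so Plancherel's theorem gives the claim.
\end{proof}

\section{Proof of the main theorem}\label{sc:upper}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $\gamma>0$, assertion~(i) is Proposition~\ref{prop:liminf} with $\sigma_\e'=\sigma_\e$. For $\gamma=0$ it holds even without stability, by~\cite[Remark~3.3]{AIR}, because Bouchitt\'e's integrand is $\bar j^*(\tau)=|\tau|_1^2/(2\Y)$ in our setting~\cite{Bouchitte}.

We turn to~(ii). By~(i) and a diagonal argument, it suffices to construct, for all small $\e$, stable pairs that are arbitrarily close to $(\sigma,\mu)$ and whose energies exceed $\overline{\mathscr E}_\gamma(\sigma,\mu)$ by an arbitrarily small amount.

\emph{Step 1: Finitely many families.} Put $\lambda:=\sigma\mu$ and $\mu':=\mu-\frac{8\gamma}{\Y}|\lambda|_-\ge0$. Then $|\lambda|_1=g\mu'$ for some function $g$, and
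\begin{equation}\label{eq:split}
 \overline{\mathscr E}_\gamma(\sigma,\mu)=\frac1{2\Y}\int g^2\dd\mu' .
\end{equation}
By truncation and Lusin's theorem, there is a continuous function $g'>0$ on $\overline\Omega$ such that $g'$ and $1/g'$ are close to $g$ and $1/g$ in $L^1(|\lambda|_1)$. We replace $\lambda$ by the fields $\lambda_n$ of Lemma~\ref{lem:smooth}. We replace $\mu'$ by $|\lambda_n|_1/g'$ plus a positive continuous function that approximates $\one_{\{g=0\}}\mu'$ weakly*. In this way we reduce to the case that $\lambda$ is smooth and $\mu'$ is a positive continuous function. Decreasing $\mu'$ slightly, we may assume that the total mass is less than $1$.

Cover $\overline\Omega$ by a fine grid of slightly enlarged open squares, and take a subordinate partition of unity. On each square, approximate $\lambda$ by a constant matrix with nonzero eigenvalues and rational eigendirections. Divide $\mu'$ between the two directions in proportion to the moduli of the eigenvalues. The remainder of $\lambda$ is smooth and uniformly small. We expand it along three fixed rational directions and give these a small mass.

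This produces finitely many \emph{families}. Each consists of an open square $U_i$, a unit vector $q_i$ of rational direction, a function $a_i\in C_c^\infty(U_i)$, and numbers $m_i,P_i>0$ with $a_i\ge-P_i$. They satisfy
\[
 \lambda=\sum_ia_i\,q_i\otimes q_i\qquad\text{on }\overline\Omega .
\]
The functions $\sum_im_i\one_{U_i}$ and $\sum_iP_i\one_{U_i}$ are as close as we wish to $\mu'$ and $|\lambda|_-$ in $L^1(\Omega)$. The number $\sum_i\int_\Omega a_i^2/(2\Y m_i)\dd x$ exceeds~\eqref{eq:split} by as little as we wish.

We now choose, in this order, a small $\alpha$, then $\e$, then a fine period $\per$ with $1/\per\in\mathbb N$, and finally a cell size $h$. Each is small in terms of the previous ones. The constants $C$ may depend on the families and on $\alpha$. Further dependence is shown by subscripts.

\emph{Step 2: The periodic pattern.} For the family $i$ we take the wall of Section~\ref{sc:wall} with
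\[
 \beta_i:=\frac{4(1+\alpha)(\gamma+\alpha)P_i}{\Y m_i}\,\kappa(\e),\qquad|K_i|=m_i\e .
\]
By~\eqref{eq:wallmass}, this can be arranged by a suitable choice of $\rho_i$ and $G_i$, and then $G_i\kappa(\e)\to(\frac12-\alpha)^{-1}$. For small $\e$ we thus have
\begin{equation}\label{eq:beta}
 \delta_\e\frac{P_i}{m_i}\le\frac{\Y\beta_i}{4(1+\alpha)},\qquad G_i\beta_i|K_i|=\Bigl(\frac{8\gamma P_i}{\Y}+O(\alpha)\Bigr)\e ,
\end{equation}
where the constant in $O(\alpha)$ does not depend on $\alpha$.

Choose $k_i\in\Z^2\setminus\{0\}$ orthogonal to $q_i$. In the conformal coordinates given by $k_i^\perp$ and $k_i$, place one wall at each integer height. In every gap $J$, for each sign and each $l\in\Z$, insert a \emph{bar}. This is the parallelogram swept out by the segments from $(x,y_0)$ to $(x\pm h_J,y_1)$, as $x$ runs through the \emph{base} $l\per+(0,b_J\per/2)$.

Bars of different families may overlap, and we deal with this as follows. Let $M$ be twice the number of families. To \emph{widen} a bar means to make its base $M$ times longer. With all bars widened, each family is a $\Z^2$-periodic set of density at most $C\e$. By Fubini's theorem, we can translate the families so that any two of these sets intersect in a set of density at most $C\e^2$. Call a bar \emph{crowded} if more than the fraction $\sqrt\e$ of it is covered by widened bars of other families. We widen the crowded bars and no others. This adds a density of at most $C\e^{3/2}$.

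Let $n(x)\le M$ be the number of bars containing $x$. On a bar that is not crowded, the mean of $n$ is at most $1+C(\sqrt\e+\beta_i)$. Let $\Gamma$ be a bar with unit direction $d$, and let $[v]_\Gamma$ be the mean of $[v]_J^\pm$ over its base. Then $[v]_\Gamma$ is twice the integral of $e(v)d\cdot d$ over $\Gamma$, divided by the length of the base. So the Cauchy--Schwarz inequality and~\eqref{eq:young} give, for crowded and other bars alike,
\begin{equation}\label{eq:bar}
 \Y\,\frac{b_J\per}{8h_J}\,\bigl|[v]_\Gamma\bigr|^2\le(1+o(1))\int_\Gamma\frac1n\dpr{\Cbb e(v),e(v)}\dd x .
\end{equation}
From now on, $o(1)$ refers to $\e\downarrow0$.

We also use a \emph{background lattice}. It consists of the strips of width $\alpha\e\per$ around the lines on which $x_1$, $x_2$ or $x_1+x_2$ belongs to $\per\Z$. For a set $\mathcal I$ of families, the \emph{pattern} of $\mathcal I$ is the union of the background lattice, the bars of these families, and the $10\per$-neighborhoods of their chords. By~\eqref{eq:wallmass} and~\eqref{eq:beta}, its density is
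\[
 \e\Bigl(\sum_{i\in\mathcal I}\bigl(m_i+8\gamma P_i/\Y\bigr)+O(\alpha)\Bigr).
\]
In the open unit square, choose finitely many disjoint closed discs that avoid the closure of the pattern and fill its complement up to an area $\e^2$. We surround them by disjoint annular collars that also avoid the pattern.

\emph{Step 3: The shape and the stress.} Rescale everything by $h$, and consider the cells of the grid $h\Z^2$. Cells within distance $30h$ of $\partial\Omega\cup\bigcup_i\partial U_i$ are left solid. From every other cell in $\Omega$, remove the discs belonging to the set of families whose squares $U_i$ contain that cell. The result is a smooth domain $\omega\subset\Omega$ with $\partial\Omega\subset\partial\omega$. As $h\downarrow0$, the function $\e^{-1}\one_\omega$ converges weakly* to
\[
 \sum_i(m_i+8\gamma P_i/\Y)\one_{U_i\cap\Omega}+O(\alpha).
\]

Let $\mathsf K_i$ be the union of the rescaled chords of the family $i$. Choose a periodic function $Y_i$ such that
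\[
 |k_i|^2Y_i''(k_i\cdot x/h)=\frac{\one_{\mathsf K_i}(x)}{m_i\e}-1,\qquad|Y_i|+|Y_i'|\le C .
\]
Let $0\le\chi\le1$ vanish within distance $10h$ of $\partial\Omega$ and equal $1$ beyond distance $20h$, with $|\nabla^l\chi|\le Ch^{-l}$ for $l=1,2$. Cofactors of Hessians are symmetric and divergence-free. Hence the field
\[
 \Lambda:=\lambda+\sum_i\cof\nabla^2\bigl(h^2\chi a_iY_i(k_i\cdot x/h)\bigr)
 =\sum_i\frac{\chi a_i}{m_i\e}\one_{\mathsf K_i}\,q_i\otimes q_i+R
\]
balances $f$. Here $|R|\le C$ within distance $20h$ of $\partial\Omega$, and $|R|\le Ch$ elsewhere.

On the union of a removed disc and its collar, $\Lambda=R$ is divergence-free. So it equals $\cof\nabla^2\Psi$ there, for a function $\Psi$ that vanishes to first order at the center. We multiply $\Psi$ by a function that vanishes on the disc and equals $1$ near the outer edge of the collar. After this change $\Lambda$ vanishes outside $\omega$ and still balances $f$. The bound $Ch$ on $R$ becomes $C_{\e,\per}h$.

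Put $\sigma_\e:=\e\Lambda$ and $\mu_\e:=\e^{-1}\one_\omega\dd x$. As $h\downarrow0$, we have $\sigma_\e\mu_\e\to\lambda$ weakly*. Since chords of different families overlap in density $O(\e^2)$,
\[
 \limsup_{h\downarrow0}\int j^*(\sigma_\e)\dd\mu_\e\le\sum_i\int_\Omega\frac{a_i^2}{2\Y m_i}\dd x+C\e .
\]
The mass of $\mu_\e$ is slightly less than $1$. We make it equal to $1$ by shrinking the discs, with $\sigma_\e=0$ on the added material. This preserves the energy, the equilibrium and~\eqref{eq:stable}. It therefore remains to prove~\eqref{eq:stable} for the shape before shrinking.

\emph{Step 4: A coarse Korn inequality.} Let $v$ be as in~\eqref{eq:stable}, and put $\mathrm{En}:=\int_\omega\dpr{\Cbb e(v),e(v)}\dd x$. Let $\mathsf S$ be the union of the sets $\mathsf K_i\cap U_i\cap\Omega$ and of the points of $\Omega$ within distance $25h$ of $\partial\Omega\cup\bigcup_i\partial U_i$. We claim that there is $\tilde v\in H^1(\Omega;\R^2)$ with
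\begin{equation}\label{eq:coarse}
 \tilde v=v\quad\text{on }\mathsf S,\qquad\e\int_\Omega|\nabla\tilde v|^2\dd x\le C\,\mathrm{En}.
\end{equation}
At each node of the background lattice, average $v$ over the disc of diameter $\alpha\e\per h$. Let $v^\triangle$ be the piecewise affine interpolation of these averages. Integrating along the three edges of a triangle shows that $\int|e(v^\triangle)|^2$ over the triangle is at most $C/\e$ times $\int|e(v)|^2$ over the adjacent strips.

Next consider a triangle that lies in a solid disc of comparable size. Korn's inequality and the embedding of $H^1$ into $L^4$ show that, on the triangle, $\|v-v^\triangle\|_{L^2}\le C\e^{-1/2}\per h\,\|e(v)\|_{L^2}$, with the last norm taken over the disc. The $10\per h$-neighborhood of $\mathsf S$ in $\Omega$ is solid. So we can pass from $v$ on $\mathsf S$ to $v^\triangle$ across a layer of width $\per h$. This gives $\tilde v$ with $\e\int_\Omega|e(\tilde v)|^2\le C\,\mathrm{En}$. Since $\tilde v=v$ on $\partial\Omega$, we have $\int_\Omega\curl\tilde v=0$. Korn's inequality in $\Omega$ now yields~\eqref{eq:coarse}.

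Similarly, extending $v$ from the collars into the discs gives $\int_\omega|\nabla v|^2\le C_{\e,\per}\mathrm{En}$. Hence the contribution of $\e R$ to~\eqref{eq:stable} is at most
\begin{equation}\label{eq:residual}
 C\delta_\e\e\int_{\mathsf S}|\nabla v|^2\dd x+C_{\e,\per}h\,\mathrm{En}=o(1)\,\mathrm{En}.
\end{equation}

\emph{Step 5: Stability of the walls.} By~\eqref{eq:beta}, the rest of the second term in~\eqref{eq:stable} is at least $-\mathcal N$, where
\[
 \mathcal N:=\sum_i\frac{\Y\beta_i}{4(1+\alpha)}\int_{\mathsf K_i\cap\supp(\chi a_i)}|\partial_{q_i}v|^2\dd x .
\]
For each wall of the family $i$, consider the maximal segments of its bottom line on which the distance to $\R^2\setminus(U_i\cap\Omega)$ exceeds $3h$. Keep those on which this distance reaches $9h$. The parts of the wall above them cover $\mathsf K_i\cap\supp(\chi a_i)$, and this set stays at a distance of at least $6h$ from their ends.

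Fix such a segment. We use the coordinates of Section~\ref{sc:wall}, in which the unit length is $h/|k_i|\le h$. Integrals of squared gradients do not change under this rescaling. A neighborhood of each end of the segment is solid. In a unit square at each end, we interpolate between $v$ and the rigid motion provided by Korn's inequality on that square. We then continue by this rigid motion. This defines a field $V$ as in Lemma~\ref{lem:wall}, and $\int|e(V)|^2\le C\int|e(v)|^2$ on the end squares. Summing over all segments and families, we obtain $\sum\Wc(V)\le C\,\mathrm{En}$.

We next estimate $\Bc(V)$. Near the ends we integrate $e(V)$ across the gaps, which are solid there. Since $b_J\le\beta_i$, these parts contribute at most $C\beta_i\mathrm{En}$. Elsewhere $V=v$. We replace $[v]_J^\pm$, on each interval $l\per+(0,\per)$, by the mean $[v]_\Gamma$ for the corresponding bar. The trace and Poincar\'e inequalities on squares of side $\per$ in the adjacent chords show that the weighted squared errors add up to at most $C_\e\per\int_{\mathsf S}|\nabla v|^2$. By~\eqref{eq:coarse}, this is $o(1)\mathrm{En}$ for small $\per$. Finally, we sum~\eqref{eq:bar} over the bars. The weights $1/n$ add up to at most $1$ at every point, so
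\[
 \Y\sum\Bc(V)\le(1+o(1))\,\mathrm{En}.
\]

On $\mathsf K_i\cap\supp(\chi a_i)$ we have $V=v$ and $\varsigma*V=\varsigma*\tilde v$. Consider the strip of unit width above the segment. The one-dimensional Sobolev inequality in $y$ bounds $\sup_y\int|\partial_x(\varsigma*\tilde v)|^2\dd x$ by $C$ times $\int|\nabla\tilde v|^2$ over that strip. Here the $x$-integral is taken over the segment without its first and last units. Since $|K_i|=m_i\e$, inequality~\eqref{eq:coarse} gives
\[
 \sum\int_{\mathsf K_i\cap\supp(\chi a_i)}|\partial_x(\varsigma*V)|^2\le C\e\int_\Omega|\nabla\tilde v|^2\dd x\le C\,\mathrm{En}.
\]
We split $\partial_xV$ into $\partial_x(V-\varsigma*V)$ and $\partial_x(\varsigma*V)$, and apply Young's inequality and Lemma~\ref{lem:wall}. This gives
\[
 \mathcal N\le\frac{1+\alpha/2}{1+\alpha}\,(1+o(1))\,\Y\sum\Bc(V)+o(1)\,\mathrm{En}\le\Bigl(\frac{1+\alpha/2}{1+\alpha}+o(1)\Bigr)\mathrm{En}.
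\]
Together with~\eqref{eq:residual}, this proves~\eqref{eq:stable} for small $\e$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $(\sigma,\mu)\in X(\Omega)$ have finite limit energy, and let $\lambda$ and $\mu'$ be as in Step~1 above. Testing the equilibrium equation with $x$ gives Maxwell's identity $\tr\lambda(\overline\Omega)=\int f\cdot x$. By~\eqref{eq:norms},
\[
 |\lambda|_-(\overline\Omega)=\frac12\Bigl(|\lambda|_1(\overline\Omega)-\int f\cdot x\Bigr)\ge\mathfrak c .
\]
Since $f\neq0$, we have $\mu'\ne0$, and hence $8\gamma\mathfrak c<\Y$. By~\eqref{eq:split} and the Cauchy--Schwarz inequality,
\[
 \overline{\mathscr E}_\gamma(\sigma,\mu)\ge\frac{|\lambda|_1(\overline\Omega)^2}{2\bigl(\Y-8\gamma|\lambda|_-(\overline\Omega)\bigr)}\ge\frac{\mathfrak m^2}{2\,(\Y-8\gamma\mathfrak c)} .
\]
Equality holds throughout exactly when $\lambda$ solves~\eqref{eq:michell} and $\mu'$ is a multiple of $|\lambda|_1$. Sequences of bounded energy have convergent subsequences~\cite[Proposition~3.1]{AIR}. So Theorem~\ref{thm:main} gives all assertions except the last one.

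The elastic stress $\sigma_\e^{\rm el}$ minimizes $\int j^*(\cdot)\dd\mu_\e$ among all stresses that balance $f$. Hence
\[
 \int j^*(\sigma_\e)\dd\mu_\e=\int j^*(\sigma_\e^{\rm el})\dd\mu_\e+\int j^*(\sigma_\e-\sigma_\e^{\rm el})\dd\mu_\e .
\]
Along any convergent subsequence, we apply Proposition~\ref{prop:liminf} with $\sigma_\e'=\sigma_\e^{\rm el}$, or~\cite[Remark~3.3]{AIR} if $\gamma=0$. The Cauchy--Schwarz inequality then shows that the lower limit of the first term on the right is at least $\mathfrak m^2/(2(\Y-8\gamma\mathfrak c))$. This is the limit of the left-hand side, so the second term tends to zero.
\end{proof}

\end{document}
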